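\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\dH}{\mathbb{H}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\IND}{\mathbf{1}}
\newcommand{\veps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{A unique mobility edge for the Poisson weighted infinite tree\\ and for L\'evy matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Poisson weighted infinite tree with $\alpha$-stable weights is the Galton-Watson tree which describes large L\'evy matrices. We determine the spectral type of its adjacency operator for every $\alpha\in(0,2)$. For each $\alpha<1$ there is exactly one mobility edge $E_\star\in(0,\infty)$: the spectral measure is purely absolutely continuous on $(-E_\star,E_\star)$ and purely atomic outside. The transition was predicted by Cizeau and Bouchaud, and its location by Tarquini, Biroli and Tarzia. Aggarwal, Bordenave and Lopatto proved that there is a single transition when $\alpha$ is close to $0$ or to $1$. We also show that the typical local density of states vanishes at the edge like $\exp(-c_\alpha/\sqrt{E_\star-|E|})$, up to a bounded factor and with an explicit $c_\alpha$. The same function gives the participation ratio of L\'evy matrices in a small spectral window.
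\end{abstract}

\section{Introduction}

This paper is about the end of the absolutely continuous spectrum of a random tree. For a classical family of weighted Galton-Watson trees, we find where it ends, how it ends, and what lies beyond, for all values of the parameter.

\paragraph{Extended states on random trees.}
Klein \cite{Klein} proved that the absolutely continuous spectrum of a regular tree survives a weak random potential. Keller \cite{Keller} and Bordenave \cite{Bor} obtained analogous results for Galton-Watson trees close to a deterministic tree. Arras and Bordenave \cite{AB} reached Poisson Galton-Watson trees of large mean degree, and they expect the upper part of the spectrum to be purely atomic there. In the other direction, Becker and Oltman \cite{BO} showed that barely supercritical percolation clusters on a regular tree have no absolutely continuous spectrum.

An energy which separates extended from localized states is called a \emph{mobility edge}. Abou-Chacra, Anderson and Thouless \cite{AAT} predicted that, on a tree, such energies are those at which the top eigenvalue of a transfer operator equals one. For the Anderson model on a regular tree, Aizenman and Warzel \cite{AW} proved a nearly sharp criterion of this kind. To get a phase diagram from a criterion, one must still show that the eigenvalue crosses the value one only where it is expected to. Aggarwal and Lopatto \cite{AL} did this for trees of large degree. We do it here for a model with no small or large parameter.

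\paragraph{The Poisson weighted infinite tree.}
Fix $\alpha\in(0,2)$. In the \emph{Poisson weighted infinite tree} (PWIT), each vertex has infinitely many children. The weights of the edges towards them form a Poisson process on $(0,\infty)$ with intensity $\alpha t^{-1-\alpha}\dd t$, independently for each vertex. Let $A$ be the weighted adjacency operator, $\mu_o$ its spectral measure at the root $o$, and
$$
g(z)=\langle\delta_o,(A-z)^{-1}\delta_o\rangle=\int_\dR\frac{\dd\mu_o(x)}{x-z},\qquad z\in\dH=\{\Im z>0\}.
$$
Bordenave, Caputo and Chafa\"i \cite{BCC} identified $A$ as the local limit of L\'evy matrices, that is, of symmetric random matrices whose entries have a tail of index $\alpha$. The average measure $\dE\mu_o$ is the limiting eigenvalue distribution studied in \cite{BAG,BDG}.

\paragraph{Mobility edge.}
Cizeau and Bouchaud \cite{CB} predicted that L\'evy matrices undergo a localization transition. Tarquini, Biroli and Tarzia \cite{TBT} argued that it takes place only for $\alpha<1$, at the solution of an explicit equation $\Lambda(E)=1$ which we recall in Section \ref{sec:main}.

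Bordenave and Guionnet \cite{BG13,BG17} proved forms of delocalization for $\alpha>1$ and at small energy, and a form of localization at large energy for $\alpha<2/3$. Aggarwal, Lopatto and Yau \cite{ALY} established GOE statistics for $\alpha>1$ and, for almost all $\alpha$, at small energy. The closest work to ours is that of Aggarwal, Bordenave and Lopatto \cite{ABL}. For $\alpha<1$, they proved that $\Im g(E+i\eta)$ does not vanish as $\eta\downarrow0$ if $\Lambda(E)>1$, and that it vanishes if $E$ lies in an unbounded component of $\{\Lambda<1\}$. They showed that $\Lambda(E)=1$ has a unique positive solution when $\alpha$ is close enough to $0$ or to $1$, and they left the other values of $\alpha$ open. Our first theorem gives the whole phase diagram.

\begin{theorem}\label{thm:phase}
For every $\alpha\in(0,1)$, the equation $\Lambda(E)=1$ has exactly one solution $E_\star$ in $(0,\infty)$. For $\alpha\in[1,2)$, set $E_\star=\infty$. Then, with probability one,
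\begin{enumerate}
\item[(i)] on $(-E_\star,E_\star)$, the measure $\mu_o$ is absolutely continuous and its density is positive almost everywhere;
\item[(ii)] on $\{|E|\ge E_\star\}$, the measure $\mu_o$ is purely atomic.
\end{enumerate}
\end{theorem}

The case $\alpha\ge1$ is much easier and is included for completeness.

\paragraph{Critical behaviour.}
In the physics literature, the Anderson transition on a tree is expected to have an essential singularity on the extended side, see Zirnbauer \cite{Zirn}, Mirlin and Fyodorov \cite{MF}, and Tikhonov and Mirlin \cite{TM}. Poudevigne and Wildemann \cite{PW} proved a singularity of this type for the $\dH^{2|2}$ sigma model on regular trees. We obtain it for the PWIT. For $\alpha\in(0,1)$, let $c_\alpha>0$ be the constant given in \eqref{eq:calpha} below and set
$$
\Theta(E)=\exp\Big(-\frac{c_\alpha}{\sqrt{E_\star-|E|}}\Big)\quad\hbox{if }|E|<E_\star,\qquad \Theta(E)=0\quad\hbox{if }|E|\ge E_\star .
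$$
We write $z=E+i\eta$ and $\dH_{E_0}=\{|E|\le E_0,\ 0<\eta\le1\}$. The notation $f\asymp f'$ means that $f/f'$ is bounded above and below by positive constants.

\begin{theorem}\label{thm:crit}
Let $\alpha\in(0,1)$ and $E_0>0$. The laws of $\Im g(z)/(\eta+\Theta(E))$, $z\in\dH_{E_0}$, form a tight family on $(0,\infty)$. Moreover, uniformly in $z\in\dH_{E_0}$,
$$
\dE\big[(\Im g)^{\alpha/2}\big]\asymp(\eta+\Theta(E))^{\alpha/2},\qquad \dE[\Im g]\asymp1,\qquad \dE\big[(\Im g)^2\big]\asymp\frac1{\eta+\Theta(E)} .
$$
\end{theorem}

Thus the average density of states does not see the transition, and both phases carry spectral mass. The typical density vanishes to infinite order at $E_\star$, with no power-law prefactor. At the edge itself, $\Im g$ is of order $\eta$, as in the localized phase.

\paragraph{L\'evy matrices.}
Let $(X_{ij})_{i\le j}$ be iid symmetric real variables with $\dP(|X_{ij}|>t)\sim t^{-\alpha}$ as $t\to\infty$, and let $X_{ji}=X_{ij}$. Let $(\lambda_k,\psi_k)$ be the eigenvalues and orthonormal eigenvectors of $H_n=n^{-1/\alpha}(X_{ij})_{i,j\le n}$. The weight of the coordinate $i$ in the eigenvectors with eigenvalue within about $\eta$ of $E$ is
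$$
P_i(z)=\sum_{k=1}^n\frac{\eta\,|\psi_k(i)|^2}{(\lambda_k-E)^2+\eta^2}.
$$
The \emph{participation ratio} $(\sum_iP_i)^2/(n\sum_iP_i^2)$ measures the fraction of the coordinates over which these eigenvectors are spread. Its inverse is a smoothed version of the quantity used to define localization in \cite{BG13,ABL}.

\begin{corollary}\label{cor:matrix}
Let $\alpha\in(0,1)$ and $E_0>0$. For each $z\in\dH$, the participation ratio converges in probability as $n\to\infty$ to a constant $\mathrm{PR}(z)$. Uniformly in $z\in\dH_{E_0}$, we have $\mathrm{PR}(z)\asymp\eta+\Theta(E)$. In particular, $\mathrm{PR}(E+i\eta)$ tends to $0$ with $\eta$ if and only if $|E|\ge E_\star$.
\end{corollary}

\section{Main results}\label{sec:main}

\paragraph{Model definition.}
Throughout the paper,
$$
\beta=\alpha/2,\qquad \phi=\pi\beta,\qquad \Pi(\dd\zeta)=\beta\zeta^{-1-\beta}\dd\zeta\quad\hbox{on }(0,\infty).
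$$
The vertices are the finite sequences of positive integers, and $o$ is the empty sequence. Independently for each vertex $u$, let $\zeta_{u1}>\zeta_{u2}>\cdots$ be a Poisson process of intensity $\Pi$. The edge between $u$ and $ui$ has weight $\sqrt{\zeta_{ui}}$. The sum $S=\sum_i\zeta_i$ is a positive stable variable, with $\dE e^{-tS}=\exp(-\Gamma(1-\beta)t^\beta)$. Almost surely, $A$ is essentially self-adjoint on finitely supported vectors \cite{BCC}. The letters $c,C$ denote positive constants which depend only on $\alpha$ and $E_0$.

\paragraph{Recursive equation.}
By \cite{BCC}, if $g_i$ is the analogue of $g$ for the subtree of the child $i$, then
\begin{equation}\label{eq:rec}
g=-\frac1h,\qquad h=z+\sum_{i\ge1}\zeta_ig_i .
\end{equation}
The $g_i$ are iid copies of $g$, independent of $(\zeta_i)$. We introduce
$$
Y=\Im h,\qquad a(z)=\big(\dE(\Im g)^\beta\big)^{1/\beta},\qquad y(z)=\dE(-ig)^\beta=\dE(-ih)^{-\beta}.
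$$
Campbell's formula gives, for $t>0$,
\begin{equation}\label{eq:campbell}
Y\stackrel d=\eta+aS,\qquad \dE e^{ith}=\exp\big(itz-\Gamma(1-\beta)t^\beta y\big).
\end{equation}
Since $(-ih)^{-p}=\Gamma(p)^{-1}\int_0^\infty t^{p-1}e^{ith}\dd t$, the holomorphic function $y$ solves the equation of \cite{BAG},
\begin{equation}\label{eq:y}
y=\frac1{\Gamma(\beta)}\int_0^\infty t^{\beta-1}e^{itz-\Gamma(1-\beta)t^\beta y}\,\dd t .
\end{equation}
The derivative in $y$ of the right-hand side is $-Q$, where
\begin{equation}\label{eq:Q}
Q(z)=\frac{\Gamma(1-\beta)}{\Gamma(\beta)}\int_0^\infty t^{2\beta-1}e^{itz-\Gamma(1-\beta)t^\beta y}\,\dd t .
\end{equation}
For $\alpha<1$, both $y$ and $Q$ extend smoothly to the real axis (Lemma \ref{lem:real}).

\paragraph{The mobility edge equation.}
Let $\alpha<1$. For $s\in(\beta,1-\beta)$, let $\Lambda_s(z)$ be the positive root of
\begin{equation}\label{eq:Lambda}
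\Lambda_s^2-2K_s\sin\phi\,\Re Q\,\Lambda_s-K_s^2\big(\sin^2\pi s-\sin^2\phi\big)|Q|^2=0,
\end{equation}
where
$$
K_s=\frac{\Gamma(1+\beta)\,\Gamma(s-\beta)\,\Gamma(1-s-\beta)}{\pi\,\Gamma(1-\beta)} .
$$
The other root is negative. We set $\Lambda=\Lambda_{1/2}$. Up to notation, $\Lambda(E)=1$ is the equation of \cite{TBT,ABL}. It describes a circle in the variable $Q$. Indeed, let
$$
\gamma=K_{1/2}\cos^2\phi=\frac{\pi\,\Gamma(1+\beta)}{\Gamma(1-\beta)\,\Gamma(1/2+\beta)^2},\qquad \Psi=\gamma Q+\sin\phi .
$$
The polynomial in \eqref{eq:Lambda}, for $s=1/2$, takes the value $(1-|\Psi|^2)/\cos^2\phi$ at $1$. Hence $\Lambda-1$ is the product of $|\Psi|^2-1$ and a smooth positive function. The function $\Lambda(E)$ is even, because $Q(-\bar z)=\overline{Q(z)}$.

\begin{theorem}\label{thm:unique}
Let $\alpha\in(0,1)$. If $E>0$ and $|\Psi(E)|\le1$, then $\frac{\dd}{\dd E}|\Psi(E)|<0$. Consequently, there is $E_\star\in(0,\infty)$ such that $\Lambda>1$ on $[0,E_\star)$, $\Lambda<1$ on $(E_\star,\infty)$ and $\Lambda'(E_\star)<0$.
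\end{theorem}

The proof has two parts. A comparison with a one-sided stable law shows that the condition $|\Psi|\le1$ confines a rescaled version $w$ of $y$ to a narrow horizontal strip. We then write the derivative of $Q$ in terms of Laplace transforms of positive functions. In the strip, their phases are controlled by a few moments. The argument is the same for all $\alpha$ and needs no computer.

\paragraph{The order parameter.}
The function $\log\Lambda_s$ is strictly convex in $s$ and symmetric about $1/2$ (Lemma \ref{lem:eigen}). We define
\begin{equation}\label{eq:calpha}
\sigma^2=\partial_s^2\log\Lambda_s(E_\star)\big|_{s=1/2},\qquad c_\alpha=\frac{\pi\sigma}{\sqrt{2|\Lambda'(E_\star)|}} .
\end{equation}

\begin{theorem}\label{thm:a}
Let $E_0>0$. Uniformly in $z\in\dH_{E_0}$, we have $a(z)\asymp\eta+\Theta(E)$ if $\alpha\in(0,1)$, and $a(z)\asymp1$ if $\alpha\in[1,2)$.
\end{theorem}

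We compare \eqref{eq:rec} with a linear equation, in which all children but one are replaced by real Cauchy variables. This projection on the real line was used for the regular tree by Drogin and Smart \cite{DS}. The linear equation has explicit eigenfunctions on $\dH$, with eigenvalues $\Lambda_s$. For $s=1/2+ik$, they oscillate as one approaches the real axis. Testing \eqref{eq:rec} against them forces $\log(1/a)$ to be within $O(1)$ of $\pi/\kappa$, where $\Lambda_{1/2+i\kappa}=1$. The role of this complex exponent was understood in the physics works \cite{Zirn,MF,TM}. The same mechanism governs a branching random walk killed by a barrier \cite{GHS}.

\paragraph{Discussion.}
Our proofs do not use the results of \cite{AW} or \cite{ABL}. They do use the scale invariance of $\Pi$, which turns the transfer operator into a $2\times2$ matrix, as in \cite{TBT,ABL}. In particular they do not cover the unweighted trees of \cite{AB}. In Corollary \ref{cor:matrix}, $n$ tends to infinity before $\eta$ tends to $0$, as in \cite{ABL}. We make no claim about a single eigenvector of $H_n$ or about local eigenvalue statistics.

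\paragraph{Organization of the paper.}
Section \ref{sec:unique} contains the projection on the real line and the proof of Theorem \ref{thm:unique}. Theorem \ref{thm:a} is proved in Section \ref{sec:a}. Section \ref{sec:spec} derives from them the three statements of the introduction.

\section{Proof of Theorem \ref{thm:unique}}\label{sec:unique}

\subsection{Projection on the real line}

Let $\xi$ be an independent standard Cauchy variable and set
$$
W=\Re h+Y\xi .
$$
Given $h$, the law of $W$ is the harmonic measure of $\dH$ seen from $h$. Thus
\begin{equation}\label{eq:mean}
\dE[f(W)\mid h]=f(h)
\end{equation}
when $f$ is bounded and holomorphic in $\dH$ and continuous up to $\dR$, and also when $f(x)=(-ix)^{-p}$ with $0<p<1$. We put
$$
y_\pm=\dE\big[|W|^{-\beta};\pm W>0\big],\qquad Q_\pm=\dE\big[|W|^{-2\beta};\pm W>0\big].
$$

\begin{lemma}[Real projection]\label{lem:real}
The following holds uniformly in $z\in\dH_{E_0}$.
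\begin{enumerate}
\item[(i)] We have $y=y_+e^{i\phi/2}+y_-e^{-i\phi/2}$ and $y_\pm\asymp1$, with an upper bound which does not depend on $E_0$. If $S'$ is an independent copy of $S$, then
\begin{equation}\label{eq:W}
W\stackrel d=E+\eta\xi-y_+^{1/\beta}S+y_-^{1/\beta}S'.
\end{equation}
The density of $W$ is bounded above, and bounded below on compact sets.
\item[(ii)] For $0<p<1$, $\dE|h|^{-p}\le\dE|W|^{-p}\le C_p$. The laws of $h$ are tight, and $c\eta\le a\le C$.
\item[(iii)] If $\alpha<1$, then $Q_\pm\asymp1$ and
\begin{equation}\label{eq:Qpm}
Q=\gamma_0\big(Q_+e^{i\phi}+Q_-e^{-i\phi}\big),\qquad \gamma_0=\Gamma(1-\beta)\Gamma(2\beta)/\Gamma(\beta).
\end{equation}
The functions $y$ and $Q$ extend to $C^\infty$ functions on $\dH\cup\dR$. Formulas \eqref{eq:y}, \eqref{eq:Q} and \eqref{eq:Qpm} remain valid for $\eta=0$, with $W$ defined by \eqref{eq:W}.
\end{enumerate}
\end{lemma}

\begin{proof}
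The formula for $y$ is \eqref{eq:mean} for $f(x)=(-ix)^{-\beta}$. For $f(x)=e^{itx}$, we find that $\dE e^{itW}$ is given by \eqref{eq:campbell} when $t>0$, which is \eqref{eq:W}. Let $\bar y=y_++y_-$. By Fourier inversion, the density of $W$ is at most $C\bar y^{-1/\beta}$. Hence $\bar y=\dE|W|^{-\beta}\le C/\bar y$, and $\bar y\le C$. The laws of $W$ are then tight, so $\bar y\ge c$. If $y_+\ge y_-$, then \eqref{eq:W} gives $\dP(-C\le W\le-1)\ge c$, so that $y_-\ge c$. The case $y_-\ge y_+$ is symmetric. Two-sided stable densities are positive and continuous, and (i) follows.

The first claim of (ii) follows from \eqref{eq:mean} and (i). In particular $\dE|g|^\beta\le C$. This gives $a\le C$, and also tightness, since $|h|\le|z|+\sum_i\zeta_i|g_i|$. The bound $a\ge c\eta$ follows from $\Im g\ge\eta/|h|^2$.

For (iii), we have $Q=\gamma_0\dE(-ih)^{-2\beta}$, and \eqref{eq:mean} gives \eqref{eq:Qpm}. As $\phi<\pi/2$, we get $\Re Q>0$ and $|1+Q|\ge1$. Differentiating \eqref{eq:y},
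$$
y'(z)=\frac{i}{\Gamma(\beta)(1+Q)}\int_0^\infty t^{\beta}e^{itz-\Gamma(1-\beta)t^\beta y}\,\dd t .
$$
Since $\Re y\ge c$, repeated differentiation shows that all derivatives of $y$ and $Q$ are bounded on $\dH_{E_0}$. The formulas pass to the limit $\eta=0$ because the density of $W$ stays bounded.
\end{proof}

\subsection{A change of variables}

In the rest of this section, $\alpha<1$ and $p=1/\beta>2$. Define
$$
F(w)=\int_0^\infty e^{-u^p-wu}\,\dd u,\qquad R(w)=-\frac{wF'(w)}{F(w)} .
$$
For $E>0$, let $w=\Gamma(1-\beta)E^{-\beta}e^{i\phi/2}y(E)$. By Lemma \ref{lem:real},
\begin{equation}\label{eq:wx}
w=x\big(\lambda e^{i\phi}+1-\lambda\big),\qquad x=\Gamma(1-\beta)E^{-\beta}(y_++y_-),\qquad\lambda=\frac{y_+}{y_++y_-}\in(0,1).
\end{equation}
We rotate the contour in \eqref{eq:y} and \eqref{eq:Q} by setting $t=iu^p/E$. This is allowed because $|\arg y|\le\phi/2$ and $\phi<\pi/2$. With $\rho=E^{-2\beta}\Gamma(1-\beta)/\Gamma(1+\beta)$, we obtain
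\begin{equation}\label{eq:curve}
w=\rho e^{i\phi}F(w),\qquad Q=-\rho e^{i\phi}F'(w)=R(w).
\end{equation}
In particular $F(w)\neq0$, and
$$
\delta:=\phi-\arg w=-\arg F(w)\in(0,\phi).
$$
Differentiating \eqref{eq:curve} in $E$ gives
\begin{equation}\label{eq:dQ}
\frac{\dd Q}{\dd E}=-\frac{2\beta}{E}\,\frac{wR'(w)}{1+Q}.
\end{equation}
Finally, an integration by parts shows that
\begin{equation}\label{eq:ipp}
1-R(w)=\frac p{F(w)}\int_0^\infty u^pe^{-u^p-wu}\,\dd u .
\end{equation}
Therefore $R'=G/F^2$, where $G$ is the Laplace transform of a positive function:
\begin{equation}\label{eq:G}
G(w)=\frac p2\int_0^\infty\!\!\int_0^\infty(u-u')(u^p-u'^p)\,e^{-u^p-u'^p-w(u+u')}\,\dd u\,\dd u' .
\end{equation}

For real $t\ge0$, let $\langle\cdot\rangle_t$ be the average for the density $e^{-u^p-tu}/F(t)$ on $(0,\infty)$. We set $m_k=\langle u^k\rangle_0=\Gamma((k+1)\beta)/\Gamma(\beta)$.

\begin{lemma}[Constants]\label{lem:const}
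\
\begin{enumerate}
\item[(i)] $m_2\le\frac\pi2m_1^2$, \ $2m_1^3\le m_3\le\pi m_1^3$ \ and \ $m_4\le\frac34\pi^2m_1^4$.
\item[(ii)] $\gamma\ge1+0.55\sin\phi$ if $\beta\le1/4$, and $\gamma\ge1.54$ if $\beta\ge1/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi=\Gamma'/\Gamma$. The function $f(t)=t\psi(1+t)=t\psi(1)+\sum_{j\ge1}t^2/(j(j+t))$ is convex on $[0,\infty)$. Since $m_k=\Gamma(1+(k+1)\beta)/((k+1)\Gamma(1+\beta))$, we get
$$
\beta\frac{\dd}{\dd\beta}\log\frac{m_k}{m_1^k}=f((k+1)\beta)+(k-1)f(\beta)-kf(2\beta)\ge0 .
$$
So $m_k/m_1^k$ lies between its values at $\beta=0$ and $\beta=1/2$. These are $2^k/(k+1)$ and $\pi^{(k-1)/2}\Gamma((k+1)/2)$, which gives (i).

The second derivative of $\log\gamma$ in $\beta$ is $\psi'(1+\beta)-\psi'(1-\beta)-2\psi'(1/2+\beta)<0$. The values of $\gamma$ at $\beta=0$, $1/4$, $1/2$ are $1$, $\pi\Gamma(5/4)/\Gamma(3/4)^3=1.547\ldots$ and $\pi/2$. By concavity, $\gamma\ge1.54$ on $[1/4,1/2]$. On $[0,1/4]$, we have $\log\gamma\ge4\beta\log1.547\ge0.55\,\phi$.
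\end{proof}

\begin{lemma}[Growth of $R$ on the real axis]\label{lem:R}
For $t>0$, we have $0<R(t)<1$ and
$$
m_1t\le R(t)\,(1-R(t))^{-\nu},\qquad \nu=\frac{1+2\beta}{2+\beta}.
$$
\end{lemma}

\begin{proof}
We drop the index $t$. We have $R=t\langle u\rangle$ and $tR'=R+R^2-t^2\langle u^2\rangle$. Integrations by parts give
$$
p\langle u^p\rangle=1-R,\qquad t\langle u^2\rangle+p\langle u^{p+1}\rangle=2\langle u\rangle .
$$
A decreasing density on $(0,\infty)$ is a mixture of uniform laws on intervals $[0,v]$. Hence $k\mapsto(k+1)\langle u^k\rangle$ is log-convex, and
$$
\frac{\langle u^{p+1}\rangle}{\langle u^p\rangle}\ge\theta\,\frac{\langle u^2\rangle}{\langle u\rangle},\qquad\theta=\frac{3(p+1)}{2(p+2)}>1 .
$$
Together, these relations give $t^2\langle u^2\rangle\le2R^2/(\theta-(\theta-1)R)$. Therefore
$$
tR'\ge R(1-R)\,\frac{\theta+(\theta-1)R}{\theta-(\theta-1)R}.
$$
The function $R\mapsto(\theta-(\theta-1)R)/(\theta+(\theta-1)R)$ is convex. It equals $1$ at $R=0$ and $1/(2\theta-1)=\nu$ at $R=1$, so it is at most $1-R+\nu R$. We deduce that $1/t\le R'/R+\nu R'/(1-R)$. Thus $t(1-R)^\nu/R$ is non-increasing in $t$, and its limit at $0$ is $1/m_1$.
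\end{proof}

\subsection{Confinement to a strip}

\begin{proposition}\label{prop:strip}
If $E>0$ and $|\Psi(E)|\le1$, then $m_1\Im w\le0.45$.
\end{proposition}

\begin{proof}
\emph{Step 1: comparison with a one-sided law.} In \eqref{eq:W},
$$
|W|\le E+y_+^{1/\beta}S+y_-^{1/\beta}S'\stackrel d=E+(y_++y_-)^{1/\beta}S .
$$
We use \eqref{eq:Qpm}, the Laplace transform of $S$, and then \eqref{eq:curve}:
$$
\Re Q=\gamma_0\cos\phi\;\dE|W|^{-2\beta}\ge\cos\phi\;\rho\,|F'(x)|=\cos\phi\;R(x)\,\frac{|w|F(x)}{x|F(w)|}.
$$
Let $r=\Re w\in(0,x)$. Since $R<1$, the function $tF(t)$ is increasing, so $|F(w)|\le F(r)\le xF(x)/r$. With $\tau=1-\cos\phi$, formula \eqref{eq:wx} gives $r/x=1-\lambda\tau$ and $|w|/x\ge\Re(we^{-i\phi})/x=1-(1-\lambda)\tau$. The product of these two numbers is at least $1-\tau=\cos\phi$. Hence
$$
\Re Q\ge\cos^2\phi\;R(x).
$$
Now $|\Psi|\le1$ implies $\gamma\Re Q\le1-\sin\phi$. We conclude that $R(x)\le1/M$, where $M=\gamma(1+\sin\phi)>1$.

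\emph{Step 2: numerical bound.} Let $t=\sin\phi$ and $B=m_1\Im w$. By \eqref{eq:wx}, $\Im w\le xt$. By Lemma \ref{lem:R}, for every $\nu'\in[\nu,1]$,
$$
B\le t\,M^{\nu'-1}(M-1)^{-\nu'} .
$$
If $\beta\le1/4$, we may take $\nu'=2/3$, and $M\ge1+1.55t+0.55t^2$ by Lemma \ref{lem:const}. Thus
$$
B^{-3}\ge\frac{(1+1.55t+0.55t^2)(1.55+0.55t)^2}{t}\ge\frac{2.4+5.4t+3.9t^2}{t}\ge11.5>0.45^{-3}.
$$
If $\beta\ge1/4$, we take $\nu'=4/5$. Then $M\ge1.54(1+t)$ gives $M\ge3.08t$ and $M-1\ge2.08t$. Thus $B^{-5}\ge3.08\cdot2.08^4>57>0.45^{-5}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:unique}}

Let $E>0$ satisfy $|\Psi(E)|\le1$, and write $w=r+ib$. By Proposition \ref{prop:strip}, $0<m_1b\le0.45$. We use the elementary inequalities
\begin{equation}\label{eq:trig}
\cos t\ge\frac\pi4-\frac{t^2}\pi,\qquad\sin t\ge t-\frac{t^2}\pi,\qquad t\ge0 .
\end{equation}
We also use that, for a positive variable $X$ and $j,k\ge0$, the ratio $\dE[X^{j+k}e^{-rX}]/\dE[X^je^{-rX}]$ is non-increasing in $r$. So ratios of moments can be bounded by their values at $r=0$. Below, $\langle\cdot\rangle=\langle\cdot\rangle_r$.

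\medskip
\noindent\emph{Step 1: $-\pi/2<\arg G(w)<0$.}
For real $t\ge0$, let $\bE_t$ be the average over $(u,u')$ for the density proportional to the integrand of $G(t)$ in \eqref{eq:G}. With $X=u+u'$, we have $G(w)=G(r)\bE_re^{-ibX}$. From $G=-FF'+w(F'^2-FF'')$ we get, near $0$,
$$
G(t)/F(0)^2=m_1-2m_2t+\tfrac12(3m_3+m_1m_2)t^2+O(t^3).
$$
By Lemma \ref{lem:const}, $\bE_0X=2m_2/m_1\ge2m_1$ and $\bE_0X^2=3m_3/m_1+m_2\le\frac72\pi m_1^2\le11m_1^2$. Hence
\begin{equation}\label{eq:X}
b^2\,\bE_rX^2\le2.23<\frac{\pi^2}4,\qquad b\,\frac{\bE_rX^2}{\bE_rX}\le2.48<\pi .
\end{equation}
By \eqref{eq:trig}, both $\bE_r\cos bX$ and $\bE_r\sin bX$ are positive.

\medskip
\noindent\emph{Step 2: $0\le\arg Q\le\phi$.}
The upper bound follows from \eqref{eq:Qpm}. For the lower bound, we take the imaginary part of \eqref{eq:ipp} and symmetrize. Since $|u-u'|\le X$,
$$
\Im Q=\frac{G(r)}{|F(w)|^2}\,\bE_r\frac{\sin b(u-u')}{u-u'}\ge\frac{bG(r)}{|F(w)|^2}\Big(1-\frac{b^2\bE_rX^2}6\Big)>0 .
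$$
It follows that $\arg\Psi$ and $\arg(1+Q)$ also lie in $[0,\phi]$.

\medskip
\noindent\emph{Step 3: $\arg(1+Q)\le\delta$.}
The number $F(w)(1+Q)=F(r)\langle(1+wu)e^{-ibu}\rangle$ has argument $\arg(1+Q)-\delta\in(-\pi/2,\pi/2)$. It is enough to check that its imaginary part is not positive. We have
$$
-\Im\big\langle(1+wu)e^{-ibu}\big\rangle=r\,\langle u\sin bu\rangle+\int_0^bt\,\langle u^2\sin tu\rangle\,\dd t .
$$
For $k\in\{1,2\}$ and $t\le b$, Lemma \ref{lem:const} gives
$$
t\,\frac{\langle u^{k+2}\rangle}{\langle u^{k+1}\rangle}\le b\,\frac{m_4}{m_3}\le0.45\cdot\frac{3\pi^2}8<\pi .
$$
By \eqref{eq:trig}, $\langle u^k\sin tu\rangle\ge0$, as required.

\medskip
\noindent\emph{Step 4: $\delta\le\pi/2-\phi$.}
We have
$$
\sin\delta=\frac{|\langle\sin bu\rangle|}{|\langle e^{-ibu}\rangle|}\le\frac{b\langle u\rangle}{|\langle e^{-ibu}\rangle|},\qquad
|Q|\ge\frac{|w|\,\langle u\cos bu\rangle}{|\langle e^{-ibu}\rangle|}.
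$$
Moreover $\langle u\cos bu\rangle\ge\langle u\rangle(1-b^2m_3/(2m_1))\ge0.68\langle u\rangle$ and $b\le|w|\sin\phi$. By Lemma \ref{lem:const}(ii), $\sin\phi\le0.68\,\gamma$ for all $\beta$. Therefore $\sin\delta\le\gamma|Q|$. Finally, $|\Psi|\le1$ and $\Re Q\ge0$ give $\gamma|Q|\le\cos\phi$.

\medskip
\noindent\emph{Step 5: conclusion.}
By \eqref{eq:dQ} and $R'=G/F^2$, the number $-\frac{\dd}{\dd E}\log\Psi$ is a positive multiple of $wG/(F^2(1+Q)\Psi)$. Its argument is
$$
\chi+\arg G(w),\qquad\hbox{where}\quad\chi=(\phi-\arg\Psi)+(\delta-\arg(1+Q)).
$$
By Steps 2, 3 and 4, $0\le\chi\le\phi+\delta\le\pi/2$. By Step 1, $\chi+\arg G(w)\in(-\pi/2,\pi/2)$. Hence $\frac{\dd}{\dd E}\log|\Psi|<0$.

At $E=0$, the integrals \eqref{eq:y} and \eqref{eq:Q} are explicit and give $Q=1$. So $\Psi(0)=\gamma+\sin\phi>1$. As $E\to\infty$, $y$ stays bounded, so $w\to0$, $Q\to0$ and $\Psi\to\sin\phi<1$. The function $|\Psi|$ thus takes the value $1$, and its derivative is negative whenever it does. It therefore takes this value exactly once. \qed

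\section{Proof of Theorem \ref{thm:a}}\label{sec:a}

Until Subsection \ref{subsec:end}, we assume $\alpha<1$. All estimates are uniform in $z\in\dH_{E_0}$.

\subsection{Linearization}

For $u\in\dH$, we set
$$
q(u)=\frac{\Im u}{|u|},\qquad\ell(u)=\log\frac1{q(u)},\qquad e_s(u)=|u|^\beta q(u)^s .
$$
For a function $\Phi$ on $\dH$, let $\check\Phi(u)=\Phi(-1/u)$. For instance $\check e_s(u)=(\Im u)^s|u|^{-\beta-s}$. We write $\Phi\prec e$ if $\Phi$ is locally Lipschitz and $|\Phi(u)|+\Im u\,|\nabla\Phi(u)|\le e(u)$ almost everywhere. The map $u\mapsto-1/u$ is a hyperbolic isometry, so $\Phi\prec e$ implies $\check\Phi\prec\check e$. We define two operators,
$$
\cL\Phi(u)=\dE\int\check\Phi(W+\zeta u)\,\Pi(\dd\zeta),\qquad
\cN\Phi(u)=\dE\int\frac{\zeta\Im u}{\zeta\Im u+Y}\,\check\Phi(h+\zeta u)\,\Pi(\dd\zeta).
$$
In $\dE\Phi(g)=\dE\check\Phi(h)$, we insert $1=\eta/Y+\sum_i\zeta_i\Im g_i/Y$ and apply the Mecke formula for Poisson processes. This gives the exact identity
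\begin{equation}\label{eq:mecke}
\dE\Phi(g)=\dE[(\cN\Phi)(g)]+\dE\Big[\frac\eta Y\Phi(g)\Big].
\end{equation}
We fix $\veps=\beta(1-2\beta)/5$. Then $1/2-2\veps>\beta$ and $\veps/\beta+2\beta+\veps<1$.

\begin{lemma}[Linearization error]\label{lem:lin}
Let $c_j>0$ and $|s_j-1/2|\le\veps$ for finitely many $j$. If $\Phi\prec\sum_jc_je_{s_j}$, then
$$
|\cL\Phi|\le C\sum_jc_je_{s_j},\qquad|\cL\Phi-\cN\Phi|\le Ca^\veps\sum_jc_je_{s_j-\veps}.
$$
\end{lemma}

\begin{proof}
Let $v=\zeta u$, $t=\Im v$ and $\theta=(1+|\xi|)Y/t$, so that $|W-h|\le\theta t$. We claim that
\begin{equation}\label{eq:pointwise}
\Big|\check\Phi(W+v)-\frac t{t+Y}\check\Phi(h+v)\Big|\le C\theta^\veps\sum_jc_jt^{s_j}\Big(|W+v|^{-\beta-s_j}+|h+v|^{-\beta-s_j}\Big).
\end{equation}
If $\theta>1/2$, we bound the two terms separately and use $t(t+Y)^{s-1}\le t^s$. If $\theta\le1/2$, the imaginary part and the modulus change by bounded factors along the segment from $W+v$ to $h+v$. The gradient bound and $1-t/(t+Y)\le\theta$ then give \eqref{eq:pointwise}, even with $\theta$ in place of $\theta^\veps$.

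For a complex number $x\neq0$ and $|s-1/2|\le\veps$, we use $|x+\zeta u|\ge\big||x|-\zeta|u|\big|$ and scaling:
$$
\int(\zeta\Im u)^{s-\veps}|x+\zeta u|^{-\beta-s}\,\Pi(\dd\zeta)\le C\,e_{s-\veps}(u)\,|x|^{-2\beta-\veps}.
$$
The integral converges because $s-\veps>\beta$ and $\beta+s<1$. By \eqref{eq:campbell} and $\eta\le Ca$, we have $\dE[(1+|\xi|)^pY^p]\le C_pa^p$ for $p<\beta$. Since $\veps/\beta+2\beta+\veps<1$, H\"older's inequality and Lemma \ref{lem:real}(ii) give
$$
\dE\Big[(1+|\xi|)^\veps Y^\veps\big(|W|^{-2\beta-\veps}+|h|^{-2\beta-\veps}\big)\Big]\le Ca^\veps .
$$
This proves the second bound. The first one is the same integral with $\veps$ replaced by $0$.
\end{proof}

\subsection{Eigenfunctions}

For $\beta<\Re s<1-\beta$ and $f=(f_+,f_-)\in\mathbb C^2$, consider the Poisson transform
$$
\Phi_s[f](u)=\int_\dR\Big(\frac{\Im u}{|u-t|^2}\Big)^{1-s}|t|^{\beta-s}f_{\sgn t}\,\dd t .
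$$
It is homogeneous of degree $\beta$. It is also an eigenfunction of the hyperbolic Laplacian $\Delta=(\Im u)^2\nabla^2$, with eigenvalue $s(s-1)$. The change of variables $t\mapsto-1/t$ gives
\begin{equation}\label{eq:check}
\check\Phi_s[f](u)=\int_\dR\Big(\frac{\Im u}{|u-t|^2}\Big)^{1-s}|t|^{-\beta-s}f_{-\sgn t}\,\dd t .
\end{equation}
We evaluate this at $W+\zeta u$, substitute $W+\zeta t$ for $t$, and integrate over $\zeta$ and $W$. The result is $\cL\Phi_s[f]=\Phi_s[M_sf]$, with
$$
M_s=\beta\begin{pmatrix}B_2Q_-&B_1Q_++B_3Q_-\\ B_1Q_-+B_3Q_+&B_2Q_+\end{pmatrix}.
$$
Here $B_1,B_2,B_3$ are the integrals of $\zeta^{s-\beta-1}(1+\zeta)^{-\beta-s}$ on $(0,\infty)$, and of $\zeta^{s-\beta-1}|1-\zeta|^{-\beta-s}$ on $(0,1)$ and on $(1,\infty)$. They are the Beta functions
$$
B_1=B(s-\beta,2\beta),\qquad B_2=B(s-\beta,1-s-\beta),\qquad B_3=B(1-s-\beta,2\beta).
$$
By the reflection formula,
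$$
B_1=B_2\frac{\sin(\pi s+\phi)}{\sin2\phi},\qquad B_3=B_2\frac{\sin(\pi s-\phi)}{\sin2\phi},\qquad \beta B_2=\gamma_0K_s\sin2\phi .
$$
With \eqref{eq:Qpm}, the trace of $M_s$ is $2K_s\sin\phi\,\Re Q$ and its determinant is $-K_s^2(\sin^2\pi s-\sin^2\phi)|Q|^2$. So \eqref{eq:Lambda} is the characteristic equation of $M_s$, and $\Lambda_s$ is its Perron eigenvalue for real $s$.

Let $f(s)$ be the corresponding eigenvector, normalized by $f_++f_-=1$. Since $Q_\pm\asymp1$, we have $f_\pm(s)\asymp1$ for $|s-1/2|\le\veps$. Also, $\Lambda_s$ and $f(s)$ are analytic and bounded in a disc $|s-1/2|<2k_0$ which does not depend on $z$. We set $\Phi_s=\Phi_s[f(s)]$, so that $\cL\Phi_s=\Lambda_s\Phi_s$. The constant $k_0$ may be decreased in what follows.

\begin{lemma}[Eigenvalues and eigenfunctions]\label{lem:eigen}
Let $s_0=1/2-\veps/2$ and $0<k\le k_0$.
\begin{enumerate}
\item[(i)] We have $\Lambda_s=\Lambda_{1-s}$, and $\partial_s^2\log\Lambda_s\ge c$ for $|s-1/2|\le\veps$. In particular $\Lambda_{s_0}\ge(1+c)\Lambda$, the number $\Lambda_{1/2+ik}$ is real, and $\Lambda-\Lambda_{1/2+ik}\ge ck^2$.
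\item[(ii)] $\Phi_{s_0}\asymp e_{s_0}$ and $\Phi_{1/2}\asymp(1+\ell)e_{1/2}$.
\item[(iii)] With $D(u)=2f_{\sgn\Re u}(1/2)\asymp1$,
$$
\Phi_{1/2+ik}=e_{1/2}\Big(D\,\frac{\sin k\ell}k+O(1)\Big),\qquad\Phi_{1/2}=e_{1/2}\big(D\,\ell+O(1)\big).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The symmetry can be read on \eqref{eq:Lambda}. The trigamma function is positive and decreasing, so $\partial_s^2\log B_j\ge c$ for $j=1,2,3$. The entries of $e^{-cs^2/2}M_s$ are then log-convex in $s$. By Kingman's theorem \cite{King}, the Perron eigenvalue of a positive matrix with log-convex entries is log-convex. This gives the bound on the second derivative. The rest of (i) follows by Taylor expansion at $s=1/2$.

By homogeneity, we may assume $|u|=1$. For $q\ge1/2$, the claims follow from positivity and compactness, with either choice of sign if $\Re u=0$. Let $q<1/2$ and $\tau=t-\Re u$. The range $|\tau|>1/2$ contributes $O(q^{1-\Re s})$ to $\Phi_s(u)$. For $|\tau|\le1/2$, the number $t$ has the sign of $\Re u$, and $|t|^{\beta-s}=1+O(|\tau|+q)$. For $s=s_0$, this range contributes $\asymp q^{1-s_0}q^{2s_0-1}=q^{s_0}$. For $s=1/2+ik$, it contributes
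$$
q^{1/2-ik}\Big(2f_{\sgn\Re u}(s)\int_q^1\tau^{-1+2ik}\dd\tau+O(1)\Big)=q^{1/2}\Big(2f_{\sgn\Re u}(s)\frac{\sin k\ell}k+O(1)\Big).
$$
Since $f(s)=f(1/2)+O(k)$, we obtain (iii), the second formula being the case $k=0$. Then (ii) follows.
\end{proof}

We will turn such bounds into gradient bounds with the interior estimate for the Laplacian: $\Im u\,|\nabla\Phi(u)|$ is at most $C\sup(|\Phi|+|\Delta\Phi|)$, where the supremum is over the hyperbolic unit ball around $u$. On such a ball, $e_s$ changes by a bounded factor and $\ell$ by a bounded amount. For example, $\Phi_{s_0}\prec Ce_{s_0}$ and $\Phi_{1/2+ik}\prec C(1+\ell)e_{1/2}$. In particular $\dE|\Phi_{1/2+ik}(g)|\le C\dE|g|^\beta\le C$, also for $k=0$.

Applying \eqref{eq:mecke} to $\Phi_s$, we get the balance equation
\begin{equation}\label{eq:balance}
(\Lambda_s-1)\,\dE\Phi_s(g)=\dE[(\cL-\cN)\Phi_s(g)]-\dE\Big[\frac\eta Y\Phi_s(g)\Big].
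\end{equation}

\subsection{Three estimates on the order parameter}

Fix $C_0\ge e$ such that $a\le C_0/e$ on $\dH_{E_0}$. We set
$$
L=\log(C_0/a)\ge1,\qquad\omega(t)=\sqrt t\,\log(C_0/t),\qquad\cB=(\Lambda-1)\,\dE\Phi_{1/2}(g).
$$
Note that $\omega(a)=\sqrt a\,L$ and that
\begin{equation}\label{eq:omega}
\omega(t)/\omega(t')\ge c\,(t/t')^{1/3}\qquad\hbox{for }0<t'\le t\le C_0/e .
\end{equation}

\begin{lemma}[Loss due to branching]\label{lem:loss}
We have $\cB\ge c\,\omega(a)-C\omega(\eta)$.
\end{lemma}

\begin{proof}
We use \eqref{eq:balance} with $s=1/2$. Since $Y\ge\eta$,
$$
\frac\eta Y\Phi_{1/2}(g)\le C\sqrt\eta\,|h|^{-\beta-1/2}\big(1+\log(1/\eta)+\log_+|h|\big).
$$
By Lemma \ref{lem:real}(ii), the expectation of the right-hand side is at most $C\omega(\eta)$.

For $v\in\dH$ and real $t$, \eqref{eq:mean} gives $\dE[\,|W+v-t|^{-1}\mid h]\ge|h+v-t|^{-1}$. By \eqref{eq:check}, it follows that
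$$
\dE\big[\check\Phi_{1/2}(W+v)\mid h\big]\ge\sqrt\lambda\;\check\Phi_{1/2}(h+v),\qquad\lambda=\frac{\Im v}{\Im v+Y}.
$$
Let $\Pi_g$ be the image of $\Pi\otimes\mathrm{Law}(g)$ by $(\zeta,g)\mapsto\zeta g$. We have shown that
$$
\dE[(\cL-\cN)\Phi_{1/2}(g)]\ge\int\dE\big[(\sqrt\lambda-\lambda)\,\check\Phi_{1/2}(h+v)\big]\,\Pi_g(\dd v),
$$
and the integrand is non-negative. The measure $\Pi_g$ gives mass $1-2^{-\beta}$ to $\{a\le\Im v\le2a\}$, and mass $T^{-\beta}\dE|g|^\beta$ to $\{|v|>T\}$. So, for a large constant $T$, the set $\{a\le\Im v\le2a,\ |v|\le T\}$ has mass at least $c$. Also, with probability at least $1/2$, we have $|h|\le T$ and $a/T\le Y\le Ta$. When both conditions hold, $\sqrt\lambda-\lambda\ge c$, and $\check\Phi_{1/2}(h+v)\ge c\,\omega(a)$ by Lemma \ref{lem:eigen}(ii).
\end{proof}

\begin{lemma}[Sine identity]\label{lem:sine}
If $\Lambda(z)\ge1$ and $0<k\le k_0$, then
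$$
\Big|(\Lambda_{1/2+ik}-1)\,\dE\Phi_{1/2+ik}(g)-\frac{\sin kL}{kL}\,\cB\Big|\le C\sqrt a .
$$
\end{lemma}

\begin{proof}
\emph{Step 1: moments.} Let $I_s=\dE e_s(g)$, so that $I_\beta=a^\beta$. We have $\Lambda_{s_0}\ge1+c$. Equation \eqref{eq:balance} for $s=s_0$, Lemma \ref{lem:lin} and H\"older's inequality give
$$
I_{s_0}\le Ca^\veps I_{s_0-\veps}\le Ca^\veps I_{s_0}^{1-\theta}I_\beta^\theta,\qquad\theta=\frac\veps{s_0-\beta}.
$$
Since $\veps+\beta\theta=s_0\theta$, we get $I_{s_0}\le Ca^{s_0}$. By interpolation, $I_s\le Ca^s$ for all $s\in[\beta,s_0]$.

\emph{Step 2: the test function.} Let
$$
\Xi=\Phi_{1/2+ik}-\frac{\sin kL}{kL}\,\Phi_{1/2}.
$$
We have $|\sin k\ell-(\ell/L)\sin kL|\le2k|\ell-L|$. By Lemma \ref{lem:eigen}(iii), $|\Xi|\le C(1+|\ell-L|)e_{1/2}$. Moreover $\Delta\Xi=-\Xi/4-k^2\Phi_{1/2+ik}$, and $k^2|\Phi_{1/2+ik}|\le Ce_{1/2}$. The interior estimate gives
$$
\Xi\prec C(1+|\ell-L|)\,e_{1/2}\le C\big(a^{\veps/2}e_{1/2-\veps/2}+a^{-\veps/2}e_{1/2+\veps/2}\big).
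$$
By \eqref{eq:balance}, the quantity to be bounded is $\dE[(\cL-\cN)\Xi(g)]-\dE[\eta\,\Xi(g)/Y]$. By Lemma \ref{lem:lin} and Step 1, the modulus of the first term is at most
$$
Ca^\veps\big(a^{\veps/2}I_{1/2-3\veps/2}+a^{-\veps/2}I_{1/2-\veps/2}\big)\le C\sqrt a .
$$
For the second term, we use $\dE[\eta\,e_s(g)/Y]\le\eta^s\dE|h|^{-\beta-s}\le Ca^s$ for $s=1/2\pm\veps/2$.
\end{proof}

Lemma \ref{lem:sine} will show that $\kappa L$ is close to a multiple of $\pi$. The next lemma excludes the multiples larger than $\pi$.

\begin{lemma}[Instability]\label{lem:instab}
If $0<k\le k_0$ and $\Lambda_{1/2+ik}(z)\ge1$, then $a(z)>e^{-5/k}$.
\end{lemma}

\begin{proof}
Let $\Phi=\Re\Phi_{1/2+ik}+\frac1{10}\Phi_{1/2}$. We have $\sin t+t/10\le-0.08$ on $[3.6,5]$. By Lemma \ref{lem:eigen}(iii), for small $k_0$, the function $\Phi$ is negative where $3.6\le k\ell\le5$. Define
$$
\cD=\{k\ell<3.6,\ \Phi>0\},\qquad\tilde\Phi=\Phi\,\IND_\cD .
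$$
Then $\tilde\Phi\ge0$ and $\tilde\Phi\prec Ck^{-1}e_{1/2}$. Moreover,
$$
\tilde\Phi\ge\Phi-C(1+\ell)e_{1/2}\IND_{\{k\ell>5\}}\ge\Phi-Ck^{-1}e^{-5\veps/k}e_{1/2-\veps}.
$$
The eigenvalue equations give $\cL\Phi=\Lambda_{1/2+ik}\Phi+\frac1{10}(\Lambda-\Lambda_{1/2+ik})\Phi_{1/2}$. On $\cD$, this is at least $\tilde\Phi+ck^2e_{1/2}$. Assume that $a\le e^{-5/k}$. The operator $\cL$ preserves positivity, so Lemma \ref{lem:lin} gives, on $\cD$,
$$
\cN\tilde\Phi\ge\tilde\Phi+ck^2e_{1/2}-Ck^{-1}e^{-5\veps/k}e_{1/2-\veps}\ge\tilde\Phi+\big(ck^2-Ck^{-1}e^{-1.4\veps/k}\big)e_{1/2}.
$$
For small $k_0$, we get $\cN\tilde\Phi>\tilde\Phi$ on $\cD$. Outside $\cD$, we have $\cN\tilde\Phi\ge0=\tilde\Phi$. On the other hand, $\dE\tilde\Phi(g)\ge\dE\cN\tilde\Phi(g)$ by \eqref{eq:mecke}. Hence $\dP(g\in\cD)=0$.

This is impossible. For small $k_0$, the open set $\cD$ contains the positive imaginary axis, because $\Phi_{1/2+ik}(i)$ is close to $\Phi_{1/2}(i)>0$. Since $|g_i|\le1/\eta$ and $S$ can be arbitrarily small, $-1/z$ is in the support of $g$. With positive probability, $\zeta_1$ is close to $|z|^2$, $g_1$ is close to $-1/z$, and $\sum_{i\ge2}\zeta_i$ is small. So $z-\bar z=2i\eta$ is in the support of $h$, and $i/(2\eta)\in\cD$ is in the support of $g$.
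\end{proof}

\subsection{Proof of Theorem \ref{thm:a}}\label{subsec:end}

We first take $\alpha<1$. By symmetry, we may assume $E\ge0$. We already know that $c\eta\le a\le C$. By Lemma \ref{lem:real}(iii),
\begin{equation}\label{eq:lip}
|\Lambda_{1/2+ik}(z)-\Lambda_{1/2+ik}(E)|\le C\eta,\qquad0\le k\le k_0 .
\end{equation}

\noindent\emph{Step 1: the localized phase.}
Let $E\ge E_\star$. By Theorem \ref{thm:unique}, $\Lambda(E)\le1$, so $\cB\le C\eta$. Lemma \ref{lem:loss} gives $\omega(a)\le C\omega(\eta)$. By \eqref{eq:omega}, $a\le C\eta$.

\medskip
\noindent\emph{Step 2: the extended phase, away from the edge.}
Let $E\le E_\star-\delta_0$, for some fixed $\delta_0>0$. There are constants $k,\eta_0>0$ such that $\Lambda_{1/2+ik}(z)\ge1$ when $\eta\le\eta_0$. Then $a\ge c$ by Lemma \ref{lem:instab}. For $\eta\ge\eta_0$, we use $a\ge c\eta$.

\medskip
\noindent\emph{Step 3: near the edge.}
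Let $0<E_\star-E<\delta_0$, with $\delta_0$ small. The function $\log\Lambda_{1/2+ik}(E)$ is smooth in $(E,k)$ and even in $k$. Near $(E_\star,0)$, it equals
$$
|\Lambda'(E_\star)|(E_\star-E)-\tfrac12\sigma^2k^2+O\big((E_\star-E)^2+k^4\big),
$$
and $\Lambda'(E_\star)\ne0$ by Theorem \ref{thm:unique}. So there is a small $\kappa>0$ such that
$$
\Lambda_{1/2+i\kappa}(E)=1,\qquad\frac\pi\kappa=\frac{c_\alpha}{\sqrt{E_\star-E}}+O(1).
$$
In particular $e^{-\pi/\kappa}\asymp\Theta(E)$. Also $\Lambda(E)\le1+C\kappa^2$ and $\Lambda_{1/2+0.9i\kappa}(E)\ge1+c\kappa^2$. We claim that, for a large constant $C_1$,
\begin{equation}\label{eq:claim}
a\ge C_1\eta\quad\Longrightarrow\quad a\asymp\Theta(E).
\end{equation}

Assume $a\ge C_1\eta$. By Lemma \ref{lem:loss} and \eqref{eq:omega}, $\cB\ge c\sqrt a\,L$. In particular $\Lambda(z)>1$. On the other hand, $\cB\le C(\kappa^2+\eta)$ by \eqref{eq:lip}. For large $C_1$ the term in $\eta$ can be absorbed, and $\sqrt a\,L\le C\kappa^2$. So $L$ is as large as we wish when $\delta_0$ is small, and $\eta\le C\kappa^4$. By \eqref{eq:lip}, $\Lambda_{1/2+0.9i\kappa}(z)\ge1$. Lemma \ref{lem:instab} then gives
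$$
\kappa L\le5/0.9+O(\kappa)<6<2\pi .
$$
We now apply Lemma \ref{lem:sine} with $k=\kappa$. Since $|\Lambda_{1/2+i\kappa}(z)-1|\le C\eta\le C\sqrt a$, we find
$$
\frac{|\sin\kappa L|}{\kappa L}\,\cB\le C\sqrt a,\qquad\hbox{hence}\qquad|\sin\kappa L|\le C\kappa .
$$
As $0<\kappa L<6$, either $L\le C$ or $|L-\pi/\kappa|\le C$. The first case is excluded for small $\delta_0$. This proves \eqref{eq:claim}.

From \eqref{eq:claim}, we get $a\le C(\eta+\Theta(E))$. It remains to prove that $a\ge c\,\Theta(E)$ when $a<C_1\eta$. The function $\eta'\mapsto a(E+i\eta')$ is continuous. By Lemma \ref{lem:instab}, it is larger than $e^{-5/(0.9\kappa)}$ for small $\eta'$. So there is $\eta'<\eta$ with $a(E+i\eta')=C_1\eta'$. By \eqref{eq:claim}, $\eta'\asymp\Theta(E)$. Therefore $a(z)\ge c\eta\ge c\,\Theta(E)$.

\medskip
\noindent\emph{Step 4: the case $\alpha\ge1$.}
We colour the children of the root $1$ or $2$ by independent fair coins. For every $\alpha\in(0,2)$, this gives a decomposition $h=z+\Sigma_1+\Sigma_2$ in which $\Sigma_1$ and $\Sigma_2$ are independent, and
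\begin{equation}\label{eq:halves}
\Im\Sigma_j\stackrel d=2^{-1/\beta}aS,\qquad\dE e^{it\Sigma_j}=\exp\big(-\tfrac12\Gamma(1-\beta)t^\beta y\big),\quad t>0 .
\end{equation}
Let $\alpha\ge1$, and suppose that $a(z_n)\to0$ for some $z_n\in\dH_{E_0}$. Then $\Im z_n\to0$. Along a subsequence, $(z_n+\Sigma_1,\ \Im\Sigma_1/a,\ \Sigma_2)$ converges in law to some $(X_1,S_1,X_2)$. Here $X_1$ and $X_2$ are real, $S_1>0$, and $X_2$ is independent of $(X_1,S_1)$. By \eqref{eq:halves} and $y_\pm\asymp1$, the variable $X_2$ is two-sided stable, so it has a positive continuous density. The definition of $a$ reads $1=\dE[(Y/a)^\beta|h|^{-2\beta}]$. By Fatou's lemma,
$$
1\ge\dE\big[S_1^\beta\,|X_1+X_2|^{-2\beta}\big].
$$
The right-hand side is infinite because $2\beta\ge1$. This contradiction shows that $a\ge c$. \qed

\section{Spectral measures and L\'evy matrices}\label{sec:spec}

\subsection{A conditional Wegner estimate}

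There is no diagonal potential over which to average. We use instead the two colours of \eqref{eq:halves}. Let $\mathcal F_j$ be the $\sigma$-algebra generated by the children of colour $j$, with their weights and their subtrees.

\begin{lemma}\label{lem:wegner}
For $j=1,2$ and $z\in\dH_{E_0}$, we have $\dE[\Im g(z)\mid\mathcal F_j]\le C$. Consequently, if $\mathcal Z\subset\dR$ is an $\mathcal F_j$-measurable random set of zero Lebesgue measure, then $\mu_o(\mathcal Z)=0$ almost surely.
\end{lemma}

\begin{proof}
We have $\Im g=\Re\int_0^\infty e^{ith}\dd t$. By independence, $\dE[\Im g\mid\mathcal F_1]\le\int_0^\infty|\dE e^{it\Sigma_2}|\,\dd t$. This is bounded, by \eqref{eq:halves} and $\Re y\ge c$. The case $j=2$ is symmetric. The measure $\dE[\mu_o\mid\mathcal F_j]$ thus has a locally bounded density, and it gives no mass to $\mathcal Z$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:phase}}

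The first claim is contained in Theorem \ref{thm:unique}. Each $\Sigma_j$ is the Stieltjes transform of a finite measure $\tau_j$, namely the sum over the children $i$ of colour $j$ of $\zeta_i$ times the spectral measure of the subtree at $i$. We use two standard facts. For $\mu_o$-almost every $E$, $\Im g(E+i\eta)$ does not tend to $0$ as $\eta\downarrow0$. The singular part of $\mu_o$ is carried by the set where it tends to infinity.

\medskip
\noindent\emph{Step 1: absolute continuity.}
Let $\mathcal Z$ be the set of $E\in(-E_\star,E_\star)$ at which $\Sigma_1(E+i\eta)$ does not converge to a point of $\dH$ as $\eta\downarrow0$. By Fubini's theorem, for almost every $E$, a finite limit exists almost surely. By \eqref{eq:halves} and Theorem \ref{thm:a}, its imaginary part is almost surely positive. So $\mathcal Z$ has zero Lebesgue measure, and $\mu_o(\mathcal Z)=0$ by Lemma \ref{lem:wegner}. For $E\in(-E_\star,E_\star)\setminus\mathcal Z$, the function $|g|\le1/\Im\Sigma_1$ stays bounded as $\eta\downarrow0$. Hence $\mu_o$ has no singular part in $(-E_\star,E_\star)$. Its density is $\Im h/(\pi|h|^2)$ evaluated at $E+i0$, which is positive almost everywhere.

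\medskip
\noindent\emph{Step 2: atoms.}
This is a variant of the argument of Simon and Wolff \cite{SW}. As $\eta\downarrow0$, the ratio $\Im\Sigma_j(E+i\eta)/\eta$ increases to
$$
J_j(E)=\int\frac{\dd\tau_j(x)}{(x-E)^2}.
$$
If $|E|\ge E_\star$, then $a\le C\eta$, and \eqref{eq:halves} shows that $J_j(E)$ is almost surely finite. So the set $\{|E|\ge E_\star,\ J_j(E)=\infty\}$ has zero Lebesgue measure. We apply Lemma \ref{lem:wegner} for $j=1$ and for $j=2$. Almost surely, $J=J_1+J_2$ is finite $\mu_o$-almost everywhere on $\{|E|\ge E_\star\}$. At such a point,
$$
h(E+i\eta)=h(E)+i\eta(1+J)+o(\eta),\qquad h(E)\in\dR .
$$
If $h(E)\ne0$, then $\Im g(E+i\eta)\to0$, and these points form a $\mu_o$-null set. If $h(E)=0$, then $\mu_o(\{E\})=\lim_{\eta\downarrow0}\eta\,\Im g(E+i\eta)=1/(1+J)>0$. So $\mu_o$-almost every point of $\{|E|\ge E_\star\}$ is an atom. \qed

\subsection{Proof of Theorem \ref{thm:crit}}

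The estimate on the moment of order $\alpha/2$ is Theorem \ref{thm:a}. We have $\Im g=Y/|h|^2$. By \eqref{eq:campbell} and Lemma \ref{lem:real}(ii), the laws of $Y/a$ and of $|h|$ are tight on $(0,\infty)$. This gives the tightness claim. Next, $\dE\Im g$ is $\pi$ times the density of $W$ at $0$. So $c_1\le\dE\Im g\le C$ for some $c_1>0$.

It remains to prove that $\dE(\Im g)^2\asymp1/a$. We have $\Im g\le1/Y\le1/\Im\Sigma_1$. By Lemma \ref{lem:wegner} and \eqref{eq:halves},
$$
\dE(\Im g)^2\le C\,\dE\big[1/\Im\Sigma_1\big]\le C/a .
$$
For the lower bound, note that $\dP(|h|\le t)\le2\dP(|W|\le2t)\le Ct$. For large $T$, the event $Y>Ta$ implies $\Im\Sigma_j>Ta/3$ for some $j$. By Lemma \ref{lem:wegner}, $\dE[\Im g;\,Y>Ta]\le CT^{-\beta}$. Also,
$$
\dE\big[\Im g;\,Y\le Ta,\ |h|>T^2a\big]\le Ta\,\dE\big[|h|^{-2};\,|h|>T^2a\big]\le C/T .
$$
For a large constant $T$, we thus have $\dE[\Im g;\,|h|\le T^2a]\ge c_1/2$. By the Cauchy-Schwarz inequality, $c_1^2/4\le CT^2a\,\dE(\Im g)^2$. \qed

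\subsection{Proof of Corollary \ref{cor:matrix}}

We have $P_i(z)=\Im(H_n-z)^{-1}_{ii}\in[0,1/\eta]$. We use two known results at fixed $z\in\dH$. First, $(H_n-z)^{-1}_{11}$ converges in distribution to $g(z)$ \cite[Section 2]{BCC}. Second, for every Lipschitz function $f$, the average $n^{-1}\sum_if((H_n-z)^{-1}_{ii})$ minus its expectation tends to $0$ in probability \cite[Appendix C]{BG13}. By exchangeability, $n^{-1}\sum_iP_i^k$ converges in probability to $\dE(\Im g)^k$ for $k=1,2$. Hence $\mathrm{PR}(z)=(\dE\Im g)^2/\dE(\Im g)^2$, and Theorem \ref{thm:crit} gives the result. \qed

\begin{thebibliography}{99}
\small

\bibitem{AAT} R. Abou-Chacra, P. W. Anderson and D. J. Thouless. A selfconsistent theory of localization. \emph{J. Phys. C}, 6, 1973.

\bibitem{ABL} A. Aggarwal, C. Bordenave and P. Lopatto. Mobility edge for L\'evy matrices. arXiv:2210.09458.

\bibitem{AL} A. Aggarwal and P. Lopatto. Mobility edge for the Anderson model on the Bethe lattice. arXiv:2503.08949.

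\bibitem{ALY} A. Aggarwal, P. Lopatto and H.-T. Yau. GOE statistics for L\'evy matrices. \emph{J. Eur. Math. Soc.}, 23, 2021.

\bibitem{AW} M. Aizenman and S. Warzel. Resonant delocalization for random Schr\"odinger operators on tree graphs. \emph{J. Eur. Math. Soc.}, 15, 2013.

\bibitem{AB} A. Arras and C. Bordenave. Existence of absolutely continuous spectrum for Galton-Watson random trees. \emph{Comm. Math. Phys.}, 403, 2023. arXiv:2105.10177.

\bibitem{BO} S. Becker and I. Oltman. Quantum percolation conjecture on regular trees. arXiv:2609.38017.

\bibitem{BDG} S. Belinschi, A. Dembo and A. Guionnet. Spectral measure of heavy tailed band and covariance random matrices. \emph{Comm. Math. Phys.}, 289, 2009.

\bibitem{BAG} G. Ben Arous and A. Guionnet. The spectrum of heavy tailed random matrices. \emph{Comm. Math. Phys.}, 278, 2008.

\bibitem{Bor} C. Bordenave. On quantum percolation in finite regular graphs. \emph{Ann. Henri Poincar\'e}, 16, 2015.

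\bibitem{BCC} C. Bordenave, P. Caputo and D. Chafa\"i. Spectrum of large random reversible Markov chains: heavy-tailed weights on the complete graph. \emph{Ann. Probab.}, 39, 2011.

\bibitem{BG13} C. Bordenave and A. Guionnet. Localization and delocalization of eigenvectors for heavy-tailed random matrices. \emph{Probab. Theory Related Fields}, 157, 2013.

\bibitem{BG17} C. Bordenave and A. Guionnet. Delocalization at small energy for heavy-tailed random matrices. \emph{Comm. Math. Phys.}, 354, 2017.

\bibitem{CB} P. Cizeau and J.-P. Bouchaud. Theory of L\'evy matrices. \emph{Phys. Rev. E}, 50, 1994.

\bibitem{DS} R. Drogin and C. K. Smart. The regular tree Anderson model at low disorder. arXiv:2511.10564.

\bibitem{GHS} N. Gantert, Y. Hu and Z. Shi. Asymptotics for the survival probability in a killed branching random walk. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 47, 2011.

\bibitem{Keller} M. Keller. Absolutely continuous spectrum for multi-type Galton Watson trees. \emph{Ann. Henri Poincar\'e}, 13, 2012.

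\bibitem{King} J. F. C. Kingman. A convexity property of positive matrices. \emph{Quart. J. Math.}, 12, 1961.

\bibitem{Klein} A. Klein. Extended states in the Anderson model on the Bethe lattice. \emph{Adv. Math.}, 133, 1998.

\bibitem{MF} A. D. Mirlin and Y. V. Fyodorov. Localization transition in the Anderson model on the Bethe lattice: spontaneous symmetry breaking and correlation functions. \emph{Nuclear Phys. B}, 366, 1991.

\bibitem{PW} R. Poudevigne and P. Wildemann. $\mathbb H^{2|2}$-model and vertex-reinforced jump process on regular trees: infinite-order transition and an intermediate phase. arXiv:2309.01221.

\bibitem{SW} B. Simon and T. Wolff. Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians. \emph{Comm. Pure Appl. Math.}, 39, 1986.

\bibitem{TBT} E. Tarquini, G. Biroli and M. Tarzia. Level statistics and localization transitions of L\'evy matrices. \emph{Phys. Rev. Lett.}, 116, 2016.

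\bibitem{TM} K. S. Tikhonov and A. D. Mirlin. Critical behavior at the localization transition on random regular graphs. \emph{Phys. Rev. B}, 99, 2019.

\bibitem{Zirn} M. R. Zirnbauer. Localization transition on the Bethe lattice. \emph{Phys. Rev. B}, 34, 1986.

\end{thebibliography}

\end{document}
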